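\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[letterpaper,margin=1in]{geometry}
\parskip\smallskipamount

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\scX}{\mathscr{X}}
\newcommand{\scY}{\mathscr{Y}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\title[]{Absence of points of degree four in the scaling limit of the planar minimal spanning tree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that almost surely every point has degree at most three in the scaling limit of the minimal spanning tree on the triangular lattice, and in every subsequential scaling limit on $\ZZ^2$. This answers a question of Garban, Pete and Schramm, who obtained the bound four. We also prove that every branch point has degree exactly three in the scaling limits of the Euclidean minimal spanning tree. Together, these results confirm the 1999 prediction of Aizenman, Burchard, Newman and Wilson that these trees have no branching of order greater than three. The proof treats branches as minimax geodesics and loosely echoes a scheme of Bhatia and Kavvadias from Liouville quantum gravity: along a long geodesic we place many small configurations, each of which forces nearby geodesics to meet it.
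\end{abstract}
\maketitle

\section{Introduction}
\label{sec:intro}

\subsection{Overview}
Give the edges of a graph independent uniform labels, and measure the cost of a path by its largest label. The minimal spanning tree (MST) consists of geodesics for this cost: the path in the tree between two vertices is as cheap as any other path between them. On a planar lattice, its large-scale geometry is governed by near-critical percolation.

Aizenman, Burchard, Newman and Wilson \cite{ABNW99} constructed subsequential scaling limits of three planar trees: the uniform spanning tree, the MST on $\ZZ^2$, and the Euclidean MST of a Poisson process. Distinct branch points may collide in such a limit, and distinct branches may touch, so degrees in the limit are not controlled by degrees in the graph. They proved that degrees are bounded by a deterministic constant, and predicted that there is neither branching of order greater than three nor pinching (see the second remark after \cite[Theorem 1.2]{ABNW99}). Schramm \cite{Sch00} proved this for the uniform spanning tree.

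For the MST, the best result known to us is due to Garban, Pete and Schramm \cite{GPS18a}. They proved that a version of the MST on the triangular lattice converges to a limit $\mathsf{MST}_\infty$. They showed that this limit has no pinching points, that all its degrees are at most four, and that at most countably many points have degree four. They asked for a proof that there are no such points \cite[Question 8.3(ii)]{GPS18a}.

The obstacle is that four branches meeting at a point only guarantee four open percolation arms. The corresponding exponent is strictly less than $2$ by the work of Beffara and Nolin \cite{BN11}, so a first moment bound on these arms cannot exclude such points. In this paper we exclude them by conditioning on three of the branches and blocking the fourth.

\subsection{Main results}
Let $T_\delta$ be either the MST on $\delta\ZZ^2$ or the MST of \cite{GPS18a} on the triangular lattice $\delta\TT$. The degree of a point in a scaling limit counts all the strands of the tree that emanate from it, whether or not they are joined at that point. Precise definitions are in Section \ref{sec:prelim}.

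\begin{theorem}
\label{thm:main}
Let $\cF$ be $\mathsf{MST}_\infty$, or any subsequential scaling limit of the MST on $\delta\ZZ^2$. Almost surely, every point of $\CC$ has degree at most three in $\cF$.
\end{theorem}

Since $\cF$ has branch points, the bound is optimal. It follows from an estimate for the discrete trees.

\begin{theorem}
\label{thm:discrete}
There are constants $c,C>0$ such that on both lattices, for all $\varepsilon\in(0,1)$,
\[
\limsup_{\delta\to0}\PP\left(\begin{array}{c}\text{for some $x$ with $|x|\le 1$, four vertex-disjoint paths of $T_\delta$}\\ \text{cross the annulus $\{z:\varepsilon\le|z-x|\le1\}$}\end{array}\right)\le C\varepsilon^{c}.
\]
\end{theorem}

The part of the argument that concerns branch points uses no arm exponents, and it also applies off the lattice.

\begin{theorem}
\label{thm:est}
In any subsequential scaling limit of the Euclidean MST of a planar Poisson process, almost surely every branch point has degree exactly three.
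\end{theorem}

We do not decide whether a branch of $\mathsf{MST}_\infty$ can end on its own interior, which would produce a point of degree three. Nor do we address pinching for the Euclidean MST.

\subsection{Context and proof outline}
\label{subsec:outline}
Bhatia and Kavvadias \cite{BK26} prove statements that hold along all geodesics of Liouville quantum gravity at once. Their scheme builds on \cite{BK25} and on the work of Miller and Qian \cite{MQ20} on the Brownian map, and it has two parts. Confluence reduces arbitrary geodesics to a manageable family. Then a small configuration of positive probability, which forces geodesics to share a segment, is shown to occur many times along each member of the family. We borrow the general idea of placing small configurations along a geodesic, though none of the results of those papers.

Our configuration is a \emph{gate}. Let $S$ be a subtree with three long legs, and consider three concentric annuli around its centre. Suppose that the inner and outer annuli contain circuits with labels at most $p$, and that no path with labels at most $p$ crosses the middle annulus while avoiding $S$. Then every geodesic that crosses the three annuli must meet $S$ (Lemma \ref{lem:gate}).

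For a suitable near-critical $p$ depending on the scale, the two circuits are so likely that they are present at half of the scales around every point. The condition on the middle annulus has small but positive probability. It is increasing in the labels off $S$, and so is the event that $S$ belongs to the MST. By Harris' inequality \cite{Har60}, conditioning on $S$ can therefore only help gates to appear. The idea of applying Harris' inequality to the weights off a geodesic is taken from the work of Dembin, Elboim and Peled \cite{DEP24} on first passage percolation. The role of confluence is played by Menger's theorem, which shows that a small ball sees only boundedly many choices of $S$.

This rules out a fourth strand at a branch point of the tree or of its dual. A planar argument (Lemma \ref{lem:types}) shows that the only other way to obtain four strands is to have three paths of the tree and its dual pass the same point. That case gives six percolation arms, and we treat it by near-critical stability, in the spirit of \cite{GPS18a}.

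\subsection{Notation}
We write $B(x,r)$ for the closed Euclidean ball and $A(x;r,R)=\{z:r\le|z-x|\le R\}$. A path \emph{crosses} an annulus if it meets both boundary circles. Circuits in an annulus always surround its centre. We usually write $T$ for $T_\delta$. The mesh $\delta$ is sent to $0$ before any other parameter, and all estimates are for $\delta$ small enough.

\section{Preliminaries}
\label{sec:prelim}

\subsection{Minimal spanning trees}
A \emph{cell} is an edge of $\delta\ZZ^2$ or a site of $\delta\TT$. Cells carry independent labels, uniform on $[0,1]$. On $\delta\ZZ^2$, the \emph{level} of an edge is its label. On $\delta\TT$, the endpoint of an edge with the larger label is its \emph{upper endpoint}, and that label is the level of the edge. Edges are ordered by level. On $\delta\TT$, ties are broken by the label of the other endpoint, as in \cite{GPS18a}.

The MST $T$ consists of the edges that are not the highest edge of any cycle. It is almost surely a spanning tree \cite{AM94,GPS18a}. Let $T^*$ consist of the dual edges $e^*$ with $e\notin T$, where $e^*$ has the same level and rank as $e$. A cycle that crosses a dual cycle does so at least twice, so no edge of $T^*$ is the lowest edge of a dual cycle. In particular $T^*$ has no cycles.

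A path is \emph{$p$-open} if all its levels are at most $p$, and a dual path is \emph{$p$-closed} if all its levels exceed $p$. The two cycle rules give the minimax property:
\begin{equation}
\label{eq:minimax}
\parbox{0.85\textwidth}{A path of $T$ whose ends are joined by a $p$-open path is $p$-open. A path of $T^*$ whose ends are joined by a $p$-closed dual path is $p$-closed.}
\end{equation}
On $\delta\TT$, the upper endpoints of the edges crossed by a $p$-closed dual path form a walk of sites with labels above $p$. Conversely, the boundary of the hexagons of such a walk contains a $p$-closed dual path that follows it.

\subsection{Scaling limits and degrees}
A scaling limit in the sense of \cite{ABNW99} is a collection $\cF$ of \emph{immersed trees}. These are continuous maps $f$ from a finite reference tree into the sphere, modulo reparametrisation. Convergence means that for each $k$, the sets of subtrees with $k$ leaves converge in the Hausdorff metric induced by the uniform distance. We parametrise $f$ so that it is constant on no arc.

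The degree of $x$ in $f$ is the sum of the degrees of the points of $f^{-1}(x)$ in the reference tree, where an interior point of an edge has degree two. The \emph{degree} of $x$ in $\cF$ is the supremum over $f\in\cF$. We call $x$ a \emph{branch point} if it is the image of a vertex of degree at least three under some $f\in\cF$.

\subsection{Near-critical percolation}
Let $\alpha_4(r,R)$ be the probability of four alternating arms across $A(0;r,R)$ in critical percolation of mesh $\delta$. For $k=5,6$, let $\alpha_k(r,R)$ be the probability of $k$ disjoint arms, not all of the same colour. On $\delta\TT$, arms of both colours are paths of sites. The width of the near-critical window at scale $s$ is
\[
w(s)=\frac{\delta^2}{s^2\alpha_4(\delta,s)}.
\]

\begin{proposition}
\label{prop:perc}
The following hold on both lattices, for annuli with any centre.
\begin{enumerate}
\item For each $\eta>0$ there is $K$ such that, when $\delta/s$ is small, both $A(0;s,2s)$ and $A(0;5s,6s)$ contain $(\frac12+Kw(s))$-open circuits with probability at least $1-\eta$. For each $K$ there is $q>0$ such that, when $\delta/s$ is small, a $(\frac12+Kw(s))$-open path crosses $A(0;3s,4s)$ with probability at most $1-q$. The same holds for $(\frac12-Kw(s))$-closed dual paths.
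\item Let $k\in\{4,5,6\}$ and $\delta\le r\le R\le s$. Relax the $k$-arm event by asking only that open arms have labels at most $\frac12+Kw(s)$ and closed arms have labels at least $\frac12-Kw(s)$, the arms still being disjoint. The relaxed event has probability at most $C(K)\alpha_k(r,R)$.
\item The function $\alpha_4$ is quasi-multiplicative, and
\[
\alpha_4(r,R)\ge c(r/R)^2,\qquad \alpha_5(r,R)\le C(r/R)^2,\qquad \alpha_6(r,R)\le C(r/R)^{2+c}.
\]
On $\delta\TT$ we also have $\alpha_4(r,R)\ge c(r/R)^{1.3}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Item (1) is Kesten's identification of the near-critical window \cite{Kes87}; see also \cite{Nol08} and \cite[Section 1.1]{GPS18a}. Item (2) is \cite[Proposition 1.3]{GPS18a}, which rests on \cite{DSV09,GPS18b}. For quasi-multiplicativity and the five-arm exponent $2$, see \cite{Kes87,KSZ98,Nol08}. The order of the colours matters only up to a constant factor, by \cite{Nol08} on $\TT$ and \cite{RS20} on $\ZZ^2$. The first bound on $\alpha_4$ follows, and so does the bound on $\alpha_6$, by Reimer's inequality. The last bound holds because the four-arm exponent on $\TT$ is $5/4$ \cite{SW01}.
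\end{proof}

By item (3), $w(s')\le Cw(s)$ whenever $s'\ge s$.

\section{Proof of the main results}
\label{sec:proof}

We first define the two local patterns into which four strands will be sorted. A \emph{tripod} is a union of three paths, its legs, that start from a common centre and are otherwise disjoint.

\begin{definition}
\label{def:patterns}
Let $x\in\CC$ and $0<r<R$.
\begin{enumerate}
\item The event $\scY(x;r,R)$ occurs if $T$ contains a tripod $S$ with centre in $B(x,r)$ and all three ends outside $B(x,R)$, together with a crossing $\gamma$ of $A(x;r,R)$ whose component in $T\cap A(x;r,R)$ does not meet $S$. The event $\scY^*(x;r,R)$ is defined in the same way with $T^*$.
\item A \emph{passage} is a simple path in $B(x,R)$ that has both ends on $\partial B(x,R)$ and meets $B(x,r)$. The event $\scX(x;r,R)$ occurs if there are three passages in distinct components of $(T\cup T^*)\cap B(x,R)$, at least one in $T$ and at least one in $T^*$.
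\end{enumerate}
\end{definition}

All three events persist when $r$ is increased or $R$ is decreased.

\begin{lemma}
\label{lem:types}
Let $100r_1<10r_2<r_3$. Suppose that four distinct components of $T\cap A(x;r_1/2,2r_3)$ cross this annulus. Then one of $\scX(x;2r_1,r_2/2)$, $\scY(x;2r_2,r_3/2)$ and $\scY^*(x;2r_2,r_3/2)$ occurs.
\end{lemma}

\begin{proof}
The primal and dual edges cut the plane into quadrilaterals, each with a primal and a dual vertex as opposite corners. Let $\Gamma$ be the contour that runs between $T$ and $T^*$, crossing each quadrilateral once. It has no closed loops, since $T$ and $T^*$ have no cycles. For $i=1,2,3$, approximate $B(x,r_i)$ within $O(\delta)$ by a closed Jordan domain $B_i$ made of quadrilaterals, and let $A$ be the closure of $B_3\setminus B_1$. In each of these four regions, every component of the complement of $\Gamma$ contains exactly one component of $T\cup T^*$. Call a component of $(T\cup T^*)\cap A$ a \emph{strand} if it crosses $A$.

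Let $k$ be the number of arcs of $\Gamma\cap B_3$ that enter $B_1$, and call these arcs \emph{chords}. Each chord contains exactly two crossings of $A$. The $2k$ crossings cut $A$ into sectors, each containing one strand, and the strands belong alternately to $T$ and $T^*$. By hypothesis, $k\ge4$.

The chords cut $B_3$ into $k+1$ regions, which form a tree with $k$ edges under adjacency. No other arc of $\Gamma\cap B_3$ separates two chords, because such an arc avoids $B_1$. Hence a region bordered by $d$ chords contains $d$ strands, and these lie in one component of $(T\cup T^*)\cap B_3$.

Suppose first that $d\le2$ for every region. Then the tree of regions is a path with at least four edges, so three consecutive regions have $d=2$. In each of them, join the outer ends of the two strands. The joining path visits $B_1$, since the strands are distinct. The three paths belong alternately to the two trees, and $\scX(x;2r_1,r_2/2)$ occurs.

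Otherwise some component of $(T\cup T^*)\cap B_3$ contains at least three strands. Say that it belongs to $T$, the other case being identical. Contract each strand to a point, and grow a connected subset of the component until it contains three of these points. This gives a subtree that contains three strands and meets no other strand. Pick a point of $\partial B_3$ in each of the three. Let $S$ be the subtree spanned by these points, and let $m$ be their median in $S$.

If $m\in B_2$, then $S$ and a fourth strand of $T$ show that $\scY(x;2r_2,r_3/2)$ occurs. Suppose that $m\notin B_2$. At most one of the three points is joined to $m$ within $T\cap A$, so two of the paths from $m$ to these points visit $B_1$. Each of the two contains a crosscut of $B_2$ that meets $B_1$. These crosscuts lie in distinct components of $T\cap B_2$, because the path of $T$ between them passes through $m$. By planar duality, a crosscut of $B_2$ in $T^*$ separates them, and it must also meet $B_1$. Thus $\scX(x;2r_1,r_2/2)$ occurs.
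\end{proof}

The next lemma is the deterministic fact behind the gates.

\begin{lemma}
\label{lem:gate}
If two vertex-disjoint paths of $T$ both run from one $p$-open circuit to another, then both paths are $p$-open. The same holds for $T^*$, with $p$-closed in place of $p$-open.
\end{lemma}

\begin{proof}
The two paths and an arc of each circuit form a closed walk. Let $e$ be the highest edge of the two paths. If its level exceeds $p$, then the walk uses $e$ exactly once, and so contains a cycle whose highest edge is $e$. This contradicts $e\in T$. For $T^*$, consider the lowest edge instead.
\end{proof}

A \emph{scale} is a number $s=10^{-j}$ with $j\ge1$ an integer. The \emph{middle annulus} at scale $s$ around $z$ is $A(z;3s,4s)$. Given constants $K$ and $N\ge1$, put $p(s)=\frac12+Kw(s)$. We call $s$ \emph{good} for $z$ if each of $A(z;s,2s)$ and $A(z;5s,6s)$ contains a $p(s)$-open circuit and a $(1-p(s))$-closed dual circuit. We call it \emph{very good} if, in addition, the middle annulus has at most $N$ vertex-disjoint $p(s)$-open crossings and at most $N$ vertex-disjoint $(1-p(s))$-closed dual crossings. Being good does not depend on the labels in the middle annuli around $z$.

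\begin{lemma}
\label{lem:good}
One can choose $K$ and $N$ so that for all $z\in\CC$ and $0<a<b\le1/10$,
\[
\PP(\text{at most half of the scales in $[a,b]$ are very good for $z$})\le C(a/b)^{100}.
\]
\end{lemma}

\begin{proof}
Let $\eta=10^{-202}$. By Proposition \ref{prop:perc}(1), we can choose $K$ so that a scale is good with probability at least $1-\eta/2$. Let $q$ be the corresponding constant. By the BK inequality, $n$ disjoint crossings of the middle annulus of a given type have probability at most $(1-q)^n$. For dual crossings on $\delta\TT$, note that a hexagon borders at most three vertex-disjoint dual paths. By Menger's theorem, $3n$ disjoint dual crossings therefore yield $n$ disjoint crossings by sites.

So for large $N$, a scale is very good with probability at least $1-\eta$. Distinct scales are independent. Hence at least half of $n$ given scales fail with probability at most $2^n\eta^{n/2}\le10^{-100n}$.
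\end{proof}

From now on $K$, $N$ and $q$ are fixed. On the triangular lattice, disjoint paths of $T\cup T^*$ might draw their levels from the same site. The following lemma shows that long paths do not. It is not needed for $\ZZ^2$.

\begin{lemma}
\label{lem:sites}
Fix $r\in(0,1)$ and consider $\delta\TT$. With probability tending to one as $\delta\to0$, the following hold for every edge $e$ with upper endpoint $v\in B(0,3)$ such that $e^*$ lies on a path of $T^*$ leaving $B(v,r)$ in both directions.
\begin{enumerate}
\item No path of $T$ through $v$ leaves $B(v,r)$ in both directions.
\item The six corners of the hexagon of $v$ lie in one component of $T^*\cap B(v,2r)$.
\end{enumerate}
\end{lemma}

\begin{proof}
If (2) fails, then by planar duality two corners are separated by a path of $T$ that leaves $B(v,r)$ at both ends. This path passes through $v$, so (1) fails. It is therefore enough to prove (1).

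\emph{Step 1: a sparse set of sites.} Fix $\eta>0$. Apply Proposition \ref{prop:perc}(1) at the points of a finite net. We obtain $K'$ such that, with $w=K'w(1)$ and with probability at least $1-\eta$, every annulus $A(v;r/2,r)$ with $v\in B(0,3)$ contains a $(\frac12+w)$-open circuit and a $(\frac12-w)$-closed dual circuit. We work on this event, and allow constants to depend on $K'$.

Call a site \emph{soft} if its label is within $w$ of $\frac12$. Call a soft site \emph{$s$-pivotal} if it has four alternating arms to distance $s$ in the relaxed sense of Proposition \ref{prop:perc}(2), with thresholds $\frac12\pm w$. For $\delta\le s\le1$, the expected number of $s$-pivotal sites in a ball of radius $O(s)$ is at most
\begin{equation}
\label{eq:piv}
Cw(s/\delta)^2\alpha_4(\delta,s)\le Cs^2/\alpha_4(s,1)\le Cs^{0.7}.
\end{equation}
In particular $w\le C\delta^{0.7}$.

Fix $\sigma<r/200$. Let $\mathcal G$ be the event that for no $s\in\{\delta,10\delta,100\delta,\dots\}$ with $s\le\sigma$ does $B(0,4)$ contain three $s$-pivotal sites with mutual distances in $[s,26s]$. The balls of radius $s/3$ around such sites are disjoint, so \eqref{eq:piv} gives
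\[
\PP(\mathcal G^c)\le C\sum_s s^{-2}s^{2.1}\le C\sigma^{0.1}.
\]

\emph{Step 2: a chain of increasing labels.} Suppose that $\mathcal G$ occurs and that (1) fails for $e=uv$. Let $\gamma\subset T$ and $\gamma^*\subset T^*$ be the two paths in question, cut at their first exits from $B(v,r/2)$ in each direction. By \eqref{eq:minimax}, $\gamma$ is $(\frac12+w)$-open and $\gamma^*$ is $(\frac12-w)$-closed. So $v$ is soft, and so is every site of $\gamma$ with a larger label.

Put $y_0=v$. Given $y_i$, let $d_i$ be the minimum of $\sigma$ and the distance from $y_i$ to the nearest site of $\gamma$ with a larger label. If $d_i<\sigma$, let $y_{i+1}$ be such a nearest site; otherwise stop.

As long as $y_i\in B(v,r/4)$, the site $y_i$ is $d_i$-pivotal. Indeed, up to distance $d_i$ the two arms of $\gamma$ from $y_i$ have smaller labels than $y_i$. By \eqref{eq:minimax}, no path with such labels joins them. They are therefore separated by two arms with larger labels than $y_i$.

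The site $v$ has a fifth arm. The path of $T$ from $u$ to $v$ has labels smaller than that of $v$, except at $v$ itself. It starts on the other side of $\gamma^*$ from $\gamma$ and cannot cross $\gamma^*$, so it leaves $B(v,r/2)$ before it meets $\gamma$. It avoids the two closed arms because of its labels.

We claim that for $s=10^k\delta\le10\sigma$, a run of consecutive steps of the chain that are all shorter than $s$ has total length at most $3s$. For $s=\delta$ there are no such steps. Assume the claim for some $s\le\sigma$, and consider a run of steps shorter than $10s$. Three successive steps of length at least $s$ would start from three $s$-pivotal sites with mutual distances in $[s,26s]$, which $\mathcal G$ forbids. So the run has length at most $2\cdot10s+3\cdot3s\le30s$, which proves the claim.

Consequently a run of steps shorter than $t\le\sigma$ has length at most $30t$. The argument applies up to the first exit of the chain from $B(v,r/4)$, and it shows that there is no such exit. Since labels increase along the chain, it stops at a site with $d_i=\sigma$.

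\emph{Step 3: a first moment bound.} Put $s=d_0$. If $s<\sigma$, let $y'$ be the first $y_i$ with $i\ge1$ and $d_i\ge s$, and call this value $t=d_i$. If also $t<\sigma$, let $y''$ be the first later site with $d_i\ge t$. Then
\[
s\le|y'-v|\le31s,\qquad t\le|y''-y'|\le31t,\qquad |y''-v|\ge s.
\]
The regions $B(v,s/3)$, $B(y',s/3)$, $A(y';40s,t/3)$ and $B(y'',t/100)$ are disjoint. The first is crossed by five arms and each of the others by four; the third is omitted if it is empty.

Fix $s$ and $t$ up to factors of two. By Proposition \ref{prop:perc}(2)--(3) and \eqref{eq:piv}, the expected number of such triples is at most
\[
C\,t^{-2}\cdot t^{0.7}\cdot t^{0.7}\cdot w(s/\delta)^2\alpha_5(\delta,s)\le Ct^{-0.6}w\le C\delta^{0.1}.
\]
If the chain stops at $v$ or at $y'$, the same count with one or two sites gives the bound $C(\sigma)w$. There are $O(\log^2(1/\delta))$ choices of $s$ and $t$. So the limit superior of the probability that (1) fails is at most $\eta+C\sigma^{0.1}$. Let $\sigma\to0$ and then $\eta\to0$.
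\end{proof}

We can now reduce Theorem \ref{thm:discrete} to one estimate for each pattern.

\begin{proposition}
\label{prop:Y}
If $L$ is large enough, then for all small $R>0$,
\[
\limsup_{\delta\to0}\PP\big(\scY(x;R^L,R)\cup\scY^*(x;R^L,R)\text{ occurs for some }x\in B(0,1)\big)\le R.
\]
\end{proposition}

\begin{proposition}
\label{prop:X}
If $L$ is large enough, then for all small $R>0$,
\[
\limsup_{\delta\to0}\PP\big(\scX(x;R^L,R)\text{ occurs for some }x\in B(0,1)\big)\le R.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:discrete} assuming Propositions \ref{prop:Y} and \ref{prop:X}]
Fix $L$ for which both propositions hold. We may assume that $\varepsilon$ is small. Put $c=(L+1)^{-12}$, $R_0=\varepsilon^c$ and $R_{j+1}=R_j^{L+1}$. Suppose that four vertex-disjoint paths of $T$ cross $A(x;\varepsilon,1)$. They cross each of the four disjoint annuli $A(x;R_{3i+2}/2,2R_{3i})$, $0\le i\le3$.

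If each of these annuli contained a path of $T$ joining two of the four paths, we would have four disjoint connections among four disjoint paths, and hence a cycle in $T$. So for some $i$, Lemma \ref{lem:types} applies with $(r_1,r_2,r_3)=(R_{3i+2},R_{3i+1},R_{3i})$. Since $2R_{j+1}\le(R_j/2)^L$, the two propositions bound the probability of its conclusion, summed over $i$, by $8R_0=8\varepsilon^c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Couple the discrete trees so that they converge to $\cF$ almost surely along the given sequence of meshes. Suppose that $x$ has degree at least four in some $f\in\cF$. Choose a rational $r>0$ so small that four arcs counted in the degree leave $B(x,2r)$ before returning to $x$, and that no vertex of the reference tree is mapped into $B(x,2r)\setminus\{x\}$.

For every $\varepsilon\in(0,1)$, there are then four disjoint arcs, in the interiors of edges of the reference tree, whose images cross $A(x;\varepsilon r/2,2r)$. Hence for small $\delta$, four vertex-disjoint paths of $T_\delta$ cross $A(x;\varepsilon r,r)$. By Theorem \ref{thm:discrete}, scaling and Fatou's lemma, the probability that this happens for a given $r$ and some $x\in B(0,M)$ is at most $C(1+M/r)^2\varepsilon^c$. Let $\varepsilon\to0$, and take the union over rational $r$ and integer $M$.
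\end{proof}

We now lay down the gates.

\begin{proof}[Proof of Proposition \ref{prop:Y}]
Take $L\ge10$ and write $\rho=R^L$. We first treat $\scY$.

For $y\in R^3\ZZ^2\cap B(0,2)$, let $G_y$ be the event that some scale in $[R^2,R/100]$ is very good for $y$. It depends only on labels outside $B_y:=B(y,3R^3)$. Call the scales in $[10\rho,R^3/10]$ \emph{small}. For $z\in\rho\ZZ^2\cap B(0,3)$, let $H_z$ be the event that at least half of the small scales are good for $z$. By Lemma \ref{lem:good}, the probability that some $G_y$ or some $H_z$ fails is at most
\begin{equation}
\label{eq:bad}
CR^{-6}R^{100}+C\rho^{-2}(\rho/R^3)^{100}\le R^2.
\end{equation}

\emph{Step 1: there are few tripods.} Fix $y$. Consider a pair $(\tau,m)$, where $\tau$ is a set of vertices in $B_y$ and $m\in\tau\cap B(y,R^3)$. Let $E_{\tau,m}$ be the event that $T$ contains a tripod with centre $m$ and ends outside $B(y,R/2)$ whose set of vertices in $B_y$ is exactly $\tau$. We claim that
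\begin{equation}
\label{eq:few}
\sum_{(\tau,m)}\mathbf 1_{E_{\tau,m}}\le N^3\qquad\text{on }G_y.
\end{equation}
Let $\Lambda^-$ and $\Lambda^+$ be the inner and outer open circuits at a very good scale. By Lemma \ref{lem:gate}, at most $N$ vertex-disjoint paths of $T$ join them. By Menger's theorem, there is a set $Z$ of at most $N$ vertices, on or between the circuits, that meets every path of $T$ from $\Lambda^-$ to $\Lambda^+$.

Each leg of a tripod as above meets $Z$ at or after its last visit to $\Lambda^-$, and it does not return to $B_y$ afterwards. So $(\tau,m)$ can be read off from the subtree spanned by three vertices of $Z$. This proves \eqref{eq:few}.

\emph{Step 2: each tripod has a gate.} Fix $(\tau,m)$, and let $z=z(m)$ be a point of $\rho\ZZ^2$ nearest to $m$. Let $\cI$ be the set of cells that do not touch $\tau$ and lie within $2\delta$ of a middle annulus around $z$ at a small scale. This is a deterministic set of cells in $B_y$. For a small scale $s$, let $F_s$ be the event that a $p(s)$-open path made of cells of $\cI$ crosses the middle annulus. We say that $s$ is a \emph{gate} if it is good for $z$ and $F_s$ fails. Let $W_{\tau,m}$ be the event that $H_z$ occurs and there is no gate.

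Condition on all the labels outside $\cI$. This determines $G_y$ and the set of good small scales. The events $F_s$ are independent and decreasing in the labels of $\cI$, and each has probability at most $1-q$.

On the other hand, $E_{\tau,m}$ is increasing in the labels of $\cI$. To see this, let $S\subset T$ be a tripod witnessing it. Raising labels in $\cI$ changes no label on $S$ and lowers no other edge. So an edge of $S$ that was not the highest edge of any cycle keeps this property.

There are at least $(L-4)\log_{10}(1/R)$ small scales. Choose $L$ so that $(1-q)^{(L-4)/2}\le10^{-8}$. Harris' inequality under the conditional law then gives
\begin{equation}
\label{eq:harris}
\PP(E_{\tau,m}\cap G_y\cap W_{\tau,m})\le R^8\,\PP(E_{\tau,m}\cap G_y).
\end{equation}
Sum this over $(\tau,m)$ using \eqref{eq:few}, and then over $y$. The probability that $E_{\tau,m}\cap G_y\cap W_{\tau,m}$ occurs for some $y,\tau,m$ is at most $CN^3R^2$.

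\emph{Step 3: a gate blocks the fourth path.} Suppose that all the events $G_y$ and $H_z$ occur, and that $S$ and $\gamma$ witness $\scY(x;\rho,R)$ for some $x\in B(0,1)$. Let $m$ be the centre of $S$, let $y$ be a point of $R^3\ZZ^2$ nearest to $m$, and let $\tau$ be the set of vertices of $S$ in $B_y$. Then $E_{\tau,m}$ occurs.

Since $|z(m)-x|\le2\rho$, the annuli around $z(m)$ at small scales lie in $A(x;\rho,R)$ and surround $B(x,\rho)$. At a good small scale $s$, both $S$ and $\gamma$ contain a path between the two open circuits, and these paths are vertex-disjoint. By Lemma \ref{lem:gate}, the one in $\gamma$ is $p(s)$-open. It avoids $\tau$, so $F_s$ occurs. Thus there is no gate, and $W_{\tau,m}$ occurs. Together with \eqref{eq:bad} and Step 2, this bounds the probability of $\bigcup_x\scY(x;\rho,R)$ by $CR^2$.

\emph{Step 4: the dual tree.} For $\scY^*$, repeat Steps 1--3 with $T^*$, with $\tau$ a set of dual vertices, and with $(1-p(s))$-closed paths and circuits. On $\delta\ZZ^2$, we exclude from $\cI$ the edges whose duals touch $\tau$. On $\delta\TT$, we exclude the sites whose hexagons have a corner in $\tau$, and $F_s$ asks for a crossing by sites of $\cI$ with labels above $1-p(s)$.

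In both cases the events $F_s$ are now increasing. The event $E_{\tau,m}$ is decreasing: lowering labels in $\cI$ does not affect an edge crossed by the dual tripod, so that edge remains the highest edge of some cycle. Hence \eqref{eq:harris} holds again.

Step 3 needs one addition on $\delta\TT$, where we must know that the upper endpoints along $\gamma$ in the middle annuli belong to $\cI$. Since $\gamma$ is not joined to $S$ in $T^*\cap A(x;\rho,R)$, this follows from Lemma \ref{lem:sites}(2) with $r=\rho$, outside an event whose probability tends to $0$ with $\delta$. The total bound $CR^2$ is less than $R$ for small $R$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:X}]
Take $L\ge10$ and write $\rho=R^L$. By \eqref{eq:bad}, at a cost of $R^2$ in probability we may assume that all the events $G_y$ occur. Suppose that $\scX(x;\rho,R)$ occurs. Let $y\in R^3\ZZ^2$ and $z\in\rho\ZZ^2$ be nearest to $x$, and let $s\in[R^2,R/100]$ be a good scale for $y$.

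A passage in $T$ meets the inner $p(s)$-open circuit both before and after it visits $B(x,\rho)$. By \eqref{eq:minimax}, it is $p(s)$-open in between. Likewise, a passage in $T^*$ is $(1-p(s))$-closed between its visits to the inner dual circuit. Each passage contributes two crossings of $A(z;4\rho,R^2/2)$, so we obtain six disjoint crossings, not all of the same type.

On $\delta\TT$, replace each dual crossing by a path through its upper endpoints, and apply Lemma \ref{lem:sites} with $r=\rho/4$. By part (1), these paths avoid the crossings in $T$. By part (2), they avoid each other, since two of our dual crossings can be joined in $T^*$ only by entering $B(x,\rho)$ or by leaving $B(x,R)$.

Now $w(s)\le Cw(R^2)$. So on both lattices the relaxed six-arm event of Proposition \ref{prop:perc}(2), with thresholds $\frac12\pm CKw(R^2)$, occurs in $A(z;4\rho,R^2/2)$. A union bound over $z$ shows that this has probability at most
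\[
C\rho^{-2}(\rho/R^2)^{2+c}=CR^{cL-4-2c}.
\]
This is at most $R^2$ if $L$ is large and $R$ is small.
\end{proof}

It remains to carry the gates over to the Euclidean MST.

\begin{proof}[Proof of Theorem \ref{thm:est}]
Let $\Pi$ be a Poisson process of intensity $\delta^{-2}$. The level of a segment between two points of $\Pi$ is its length, and $T$ consists of the segments that are not the longest in any cycle. It is a subgraph of the Delaunay triangulation, which is planar. We show that the bound on $\scY$ in Proposition \ref{prop:Y} holds for $T$.

Call the union of the discs of radius $p/2$ around the points of $\Pi$ the \emph{occupied set} at level $p$. Following an occupied circuit through the Voronoi cells gives a $p$-open Delaunay circuit within distance $p$ of it. Take $\eta$ as in the proof of Lemma \ref{lem:good}. Choose $p(s)$ so that, with probability exactly $1-\eta/2$, both $A(z;s,2s)$ and $A(z;5s,6s)$ contain occupied circuits at level $p(s)$. Call $s$ good for $z$ when they do. The Boolean model has a subcritical and a supercritical phase, so $p(s)/\delta$ stays in a compact subset of $(0,\infty)$.

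One of these two annuli has a vacant crossing with probability at least $\eta/4$. By the RSW theorem for vacant crossings \cite[Chapter 4]{MR96}, the middle annulus contains a vacant circuit with probability at least some $q>0$, independent of $s$ and $\delta$. Such a circuit blocks all $p(s)$-open crossings. Call a good scale very good if the middle annulus has at most $N$ vertex-disjoint $p(s)$-open crossings. Lemma \ref{lem:good} then follows as before, using the BK inequality for Poisson processes \cite[Chapter 2]{MR96}.

Lemma \ref{lem:gate} and Steps 1 and 3 in the proof of Proposition \ref{prop:Y} use only the cycle rule and planarity, so they are unchanged. In Step 2, the sum is now over finite sets $\tau\subset\Pi\cap B_y$. By the multivariate Mecke formula \cite[Theorem 4.4]{LP17}, it is enough to prove \eqref{eq:harris} for the configuration $\Pi\cup\tau$ with $\tau$ deterministic.

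Let $\cI$ be the union over small scales $s$ of the $s/4$-neighbourhoods of the middle annuli, and condition on $\Pi\setminus\cI$. This determines $G_y$ and the good small scales. Let $F_s$ be the event that a $p(s)$-open path with vertices in $\Pi$ crosses the middle annulus. These events are independent, increasing in $\Pi\cap\cI$, and of probability at most $1-q$. The event $E_{\tau,m}$ is decreasing in $\Pi\cap\cI$, because deleting points off a tripod only removes cycles. Harris' inequality for Poisson processes \cite[Chapter 2]{MR96} gives \eqref{eq:harris}, and the bound on $\scY$ follows.

Finally, suppose that the limit has a branch point $x$ of degree at least four. Since any two trees of $\cF$ are contained in a third \cite[Definition 1.1]{ABNW99}, a single $f\in\cF$ witnesses both properties. Take three arcs that start at a vertex mapped to $x$, and a fourth arc counted in the degree. As in the proof of Theorem \ref{thm:main}, for every small $R$ these arcs show that $\scY(x;R^L,R)$ occurs in the approximating trees for all small $\delta$. By Fatou's lemma and the bound on $\scY$, the probability that such an $x$ exists in a given unit ball is zero. Countably many unit balls cover the plane.
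\end{proof}

\end{document}
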